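\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ev}{\mathrm{ev}}
\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\newcommand{\pf}{\noindent Proof.\ }

\begin{document}
\centerline{\Large Quantum Loop Algebras and Monodromy Groups}
\vskip 24pt
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

The theory of Frobenius and Schur cuts irreducible representations out of a larger and more accessible one. The groups $SL_{n+1}(\C)$ and $S_\ell$ act on $(\C^{n+1})^{\otimes\ell}$, each generates the commutant of the other, and the component with the largest highest weight is the space of $S_\ell$-invariants. Chari and Pressley [2] found an affine version, a functor from modules over the affine Hecke algebra to modules over $U_q(\widehat{sl}_{n+1})$ which is an equivalence in level $\ell\le n$. Kang, Kashiwara and Kim [10] constructed such functors in other types. These results exchange one family of simple modules for another, which is equally hard to describe.

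For a simply-laced Lie algebra $\g$, Nakajima [16], [17] computed the characters of the simple modules $L(m)$ of the quantum loop algebra $U_q(L\g)$ by a recursion of Kazhdan--Lusztig type. Hernandez and Leclerc [8] proposed a direct description, by quiver Grassmannians, when $L(m)$ is \emph{real}, that is, when its tensor square is simple. Their formula holds for cluster monomials by [11], [20], and Droschl [4] has recently proved a related microlocal statement for all rigid parameters in type $A$. But non-real simple modules exist [14], and in general the cohomology of the quiver Grassmannians is too large.

In this paper we attach a duality of Frobenius--Schur type to every highest weight $m$, real or not, in all simply-laced types. On Nakajima's smooth variety $\M(W)$ we consider an explicit linear family of functions $f_\gamma$. For a generic rank one local system $\K$ on $\C^\times$, we form
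$$M_\gamma(m)=H^*_c\bigl(\M(W)\setminus f_\gamma^{-1}(1),\,(1-f_\gamma)^*\K\bigr).$$
For generic $\gamma$ this is a semisimple $U_q(L\g)$-module. We prove that $U_q(L\g)$ and the monodromy group of the family generate each other's commutants, and that \emph{the space of monodromy invariants is exactly $L(m)$} (Theorem 4.2).

We then compare $M_\gamma(m)$ with quiver Grassmannians. It is a direct sum of contributions from the critical values of $f_\gamma$. The value $0$ contributes the vanishing cycle cohomology of the Grassmannians of Hernandez and Leclerc (Theorem 5.3). For a class of weights which includes all $Y_{i,a}^rY_{j,b}^s$, the duality holds on this cohomology itself (Theorem 5.4).

The closest earlier work is Nakajima's paper [18], which uses a Fourier transform in this way for the subcategory $\mathcal C_1$ of [6]. The idea goes back to the Fourier construction of the Springer correspondence [9]. In general the sheaves to be transformed are not conic, and we use instead a twisted Radon transform, as in [1], [3]. Varagnolo and Vasserot [22] realized Kirillov--Reshetikhin modules in critical cohomology, and identified the critical loci in that case. Negu\c{t} [19] gives a different construction of all simple modules, by shuffle algebras.

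The limits of these results should be stated. They describe $L(m)$, but they give no closed formula for its character, and we do not determine the monodromy group, which depends on auxiliary choices. We have also been unable to settle the deeper conjecture of [6] that every real simple module is a cluster monomial.

\section{Quantum loop algebras and preprojective algebras}

Throughout, $\g$ is a simple Lie algebra of type $A$, $D$ or $E$, the set of nodes of its Dynkin diagram is $I$, and $q\in\C^\times$ is not a root of unity. A \emph{graded space} is a finite-dimensional vector space $V=\bigoplus V_i(a)$ graded by $I\times\C^\times$.

\subsection{}
Put $U=U_q(L\g)$. We write Drinfeld polynomials and $\ell$-weights as monomials in variables $Y_{i,a}^{\pm1}$, as in [5], with the normalization of [17]. The finite-dimensional simple $U$-modules of type 1 are the $L(m)$, where $m$ is \emph{dominant}, that is, has no negative exponent. For a graded space $V$, set
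$$A_{i,a}=Y_{i,aq}Y_{i,aq^{-1}}\prod_{j\sim i}Y_{j,a}^{-1},\qquad A^{-V}=\prod_{i,a}A_{i,a}^{-\dim V_i(a)}.$$
We fix a dominant monomial $m$, and a graded space $W$ with $m=\prod Y_{i,a}^{\dim W_i(a)}$.

\subsection{}
Let $H$ be the set of oriented edges of the Dynkin diagram, and let $\bar h$ be the reverse of $h\in H$. Choose signs with $\varepsilon(\bar h)=-\varepsilon(h)$. A path $p$ has a source $s(p)$, a target $t(p)$ and a length $|p|$; paths are composed from right to left. The preprojective algebra $\Pi$ is the quotient of the path algebra by the elements
$$r_i=\sum_{t(h)=i}\varepsilon(h)\,h\bar h\qquad(i\in I).$$
It is finite-dimensional. Fix a set $\cP$ of paths whose classes form a basis of $\Pi$.

\begin{stmt}{Definition}
The parameter space of $m$ is
$$E=\bigoplus_{p\in\cP,\ a\in\C^\times}\Hom\bigl(W_{t(p)}(aq^{-|p|-2}),\,W_{s(p)}(a)\bigr).$$
\end{stmt}

We write its elements as $\gamma=(\gamma_p)_{p\in\cP}$. By the trace pairing, $E^*$ is the space of families of maps in the opposite direction.

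\subsection{}
Let $K=\Hom_{\C^I}(\Pi,W)$ be the injective $\Pi$-module coinduced from $W$, and let $\ev:K\to W$ be evaluation at $1$. Grade $K$ so that $\ev$ and all $h\in H$ multiply degrees by $q^{-1}$. For a $\Pi$-module $N$, composition with $\ev$ identifies $\Pi$-linear maps $N\to K$ with $I$-graded linear maps $N\to W$. Thus $\gamma\in E$ defines a $\Pi$-endomorphism $\tilde\gamma$ of $K$, of degree $q^2$, by
\begin{equation}\label{gt}
\ev\circ\tilde\gamma=\sum_{p\in\cP}\gamma_p\circ\ev\circ p .
\end{equation}

\begin{stmt}{Definition}
For a graded space $V$, let $\Gr_V(\gamma)$ be the projective variety of graded $\Pi$-submodules of $K$ which are stable under $\tilde\gamma$ and have the same graded dimension as $V$.
\end{stmt}

For generic $\gamma$, the pair $(K,\tilde\gamma)$ is the generic kernel of [8], up to conventions. We shall not use this identification.

\section{Graded quiver varieties}

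This section collects what we need from [16], [17]. Sheaves are constructible complexes of $\C$-vector spaces.

\subsection{}
Given a graded space $V$, consider triples $(B,\alpha,\beta)$ of linear maps
$$B_h:V_{s(h)}(a)\to V_{t(h)}(aq^{-1}),\quad \alpha_i:W_i(a)\to V_i(aq^{-1}),\quad \beta_i:V_i(a)\to W_i(aq^{-1}).$$
Put $\mu_i=\sum_{t(h)=i}\varepsilon(h)B_hB_{\bar h}+\alpha_i\beta_i$. A triple is \emph{stable} if $\ker\beta$ contains no non-zero graded $B$-stable subspace.

On the stable triples, $\mu$ is a submersion and the group $G_V$ of graded automorphisms of $V$ acts freely. The quotient $\M(V,W)$ of the stable part of $\mu^{-1}(0)$ is therefore smooth. It is empty for all but finitely many graded dimensions, and we put $\M(W)=\coprod_V\M(V,W)$.

There is a projective morphism $\pi:\M(W)\to\M_0(W)$, where $\M_0(W)$ is the affine quotient $\mu^{-1}(0)/\!\!/G_V$ for sufficiently large $V$.

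\subsection{}
For a path $p$, let $B_p$ be the corresponding product of the $B_h$. Define
$$\kappa:\M(W)\to E^*,\qquad \kappa(B,\alpha,\beta)=(\beta B_p\alpha)_{p\in\cP},$$
and, for $\gamma\in E$,
$$f_\gamma=\langle\gamma,\kappa\rangle=\sum_{p\in\cP}\tr(\gamma_p\,\beta B_p\alpha).$$

\begin{stmt}{Lemma}
The map $\kappa$ is the composite of $\pi$ with a closed embedding $\M_0(W)\to E^*$. In particular it is proper. Its fibre over $0$ is defined by $\alpha=0$.
\end{stmt}

\pf Since $q$ is not a root of unity, the maps $B_h$ form no oriented cycles. By [15, Theorem 1.3], the $G_V$-invariant functions are generated by the matrix entries of the $\beta B_p\alpha$, where $p$ runs over all paths.

Every path is a linear combination of elements of $\cP$ and of elements $u\,r_i\,v$, where $u$ and $v$ are shorter paths. On $\mu^{-1}(0)$, the element $u\,r_i\,v$ contributes
$$-(\beta B_u\alpha_i)(\beta_iB_v\alpha).$$
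By induction on the length, every entry of every $\beta B_p\alpha$ is a polynomial without constant term in the coordinates of $\kappa$. This proves the first assertion.

If $\kappa=0$, it follows that $\ker\beta$ contains the $B$-stable subspace generated by the image of $\alpha$. Stability then gives $\alpha=0$. The converse is clear. $\Box$

\subsection{}
Let $\cL=\bigoplus_V\cL_V$, where $\cL_V=R\kappa_*\C_{\M(V,W)}$. By Lemma 3.2, Nakajima's theorem can be stated on $E^*$.

\begin{stmt}{Proposition \textup{([16, \S\S13--14, Theorem 14.3.2], [17])}}
Let $D(m)$ be the set of highest weights of the composition factors of the tensor product of fundamental modules with highest weight $m$.

\textup{(a)} There are pairwise non-isomorphic simple perverse sheaves $\IC_{m'}$ on $E^*$, and $\mathbb Z$-graded vector spaces $L_{m'}$, such that
$$\cL\cong\bigoplus_{m'\in D(m)}L_{m'}\otimes\IC_{m'}.$$
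The sheaf $\IC_m$ is the skyscraper sheaf $\delta_0$ at the origin.

\textup{(b)} There is an algebra homomorphism $U\to\Ext^*(\cL,\cL)$. Its composite with the natural projection onto $\bigoplus\End(L_{m'})$ makes $L_{m'}$ a $U$-module isomorphic to $L(m')$.

\textup{(c)} The summand of $L_{m'}$ coming from $\cL_V$ is the $\ell$-weight space of $\ell$-weight $mA^{-V}$. $\Box$
\end{stmt}

\subsection{}
Let $\Phi$ be a $\C$-linear functor from sheaves on $E^*$ to $\mathbb Z$-graded vector spaces which commutes with shifts. By Proposition 3.3 (b), $\Phi(\cL)$ is a $U$-module.

\begin{stmt}{Lemma}
If every $\Phi(\IC_{m'})$ is concentrated in degree $0$, then
$$\Phi(\cL)\cong\bigoplus_{m'\in D(m)}L(m')\otimes\Phi(\IC_{m'})$$
as $U$-modules, and $\Phi(\cL_V)$ is the $\ell$-weight space of $\ell$-weight $mA^{-V}$.
\end{stmt}

\pf The kernel of the projection in Proposition 3.3 (b) is the sum of the spaces
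$$\Hom(L_{m'},L_{m''})\otimes\Ext^k(\IC_{m'},\IC_{m''}),\qquad k>0.$$
An element of $\Ext^k(\IC_{m'},\IC_{m''})$ induces a map of degree $k$ from $\Phi(\IC_{m'})$ to $\Phi(\IC_{m''})$, which must be zero. So $\Ext^*(\cL,\cL)$ acts through $\bigoplus\End(L_{m'})$. Now apply parts (b) and (c) of the proposition. $\Box$

\section{Duality between $U_q(L\g)$ and the monodromy group}

Let $N=\dim E$, and let $\K$ be the rank one local system on $\C^\times$ with monodromy $\lambda$. For a function $w$, we write $\K(w)$ for the pull-back of $\K$ to the locus $w\ne0$, extended by zero.

\subsection{}
Let $\mathrm{pr}_1$, $\mathrm{pr}_2$ be the projections of $E\times E^*$, and let $w(\gamma,x)=1-\langle\gamma,x\rangle$. For a sheaf $F$ on $E^*$, set
$$T(F)=R\mathrm{pr}_{1!}\bigl(\mathrm{pr}_2^*F\otimes\K(w)\bigr)[N].$$
By base change, the stalk cohomology of $T(F)[-N]$ at $\gamma$ is
$$\Phi_\gamma(F)=H_c^*\bigl(E^*,F\otimes\K(1-\gamma)\bigr).$$
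In particular $T(\delta_0)=\C_E[N]$.

\begin{stmt}{Lemma}
For all but finitely many $\lambda$, each $T(\IC_{m'})$ is either zero or a simple perverse sheaf, and the non-zero ones are pairwise non-isomorphic.
\end{stmt}

\pf Take $\lambda\neq1$, and let $F$ be one of the $\IC_{m'}$. Let $j$ be the inclusion of $\Omega=\C^\times\times E^*$ in $\C\times E^*$. Define $u:\Omega\to E^*$ by $u(y_0,y)=y/y_0$. Then
$$F'=\K^{-1}(y_0)\otimes u^*F[1]$$
is a simple perverse sheaf on $\Omega$, and it determines $F$.

The monodromy of the nearby cycles of $u^*F$ along $y_0=0$ has finitely many eigenvalues. Hence, for all but finitely many $\lambda$, the monodromy of the nearby cycles of $F'$ does not have the eigenvalue $1$. For such $\lambda$ the map $j_!F'\to Rj_*F'$ is an isomorphism, so $\tilde F=j_!F'$ is a simple perverse sheaf. It is locally constant along the orbits of $\C^\times$ acting by scalars.

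We apply the Fourier--Sato transform, given by integration with compact supports over the set $\mathrm{Re}\,\langle\eta,y\rangle\le0$. After a shift by $N+1$, it is an equivalence between the categories of such perverse sheaves on $\C\times E^*$ and on $\C\times E$ [13, Theorem 3.7.9, Proposition 10.3.18]. Thus $\tilde F^\wedge[N+1]$ is simple and determines $F$.

We compute its restriction to the open set $\eta_0\ne0$. Use the coordinates $\eta=\eta_0(1,-\gamma)$ there, and write the points of $\Omega$ as $y_0(1,x)$. The pairing is then $\eta_0y_0w$, and we integrate first over $y_0$.

Where $w=0$, the result is $R\Gamma_c(\C^\times,\K^{-1})=0$. Where $w\neq0$, substitute $z=\eta_0y_0w$. Then
$$\K^{-1}(y_0)=\K^{-1}(z)\otimes\K(\eta_0)\otimes\K(w),$$
and
$$R\Gamma_c\bigl(\{z\ne0:\mathrm{Re}\,z\le0\},\K^{-1}\bigr)\cong\C[-1].$$
Integrating next over $x$, we obtain
$$\tilde F^\wedge[N+1]\big|_{\C^\times\times E}\cong\K[1]\boxtimes T(F).$$

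The restriction of a simple perverse sheaf to a Zariski open set is simple or zero. If it is non-zero, it determines the sheaf by intermediate extension. The lemma follows. $\Box$

\subsection{}
Fix $\lambda$ as in Lemma 4.1. Choose a dense Zariski open set $E^\circ\subset E$ on which each $T(\IC_{m'})[-N]$ is a local system. For $\gamma\in E^\circ$, set
$$M_\gamma(m)=\Phi_\gamma(\cL),\qquad R_{m'}=\Phi_\gamma(\IC_{m'}).$$
Since $\kappa$ is proper, the projection formula gives
$$M_\gamma(m)=\bigoplus_VM_\gamma(m)_V,\qquad M_\gamma(m)_V=H_c^*\bigl(\M(V,W)\setminus f_\gamma^{-1}(1),\K(1-f_\gamma)\bigr).$$
The group $\pi_1(E^\circ,\gamma)$ acts on these spaces. Let $G$ be the Zariski closure of its image in $GL(M_\gamma(m))$. The following is our main result.

\begin{stmt}{Theorem}
Let $m$ be any dominant monomial, and let $\gamma\in E^\circ$.

\textup{(a)} The actions of $U$ and $G$ on $M_\gamma(m)$ commute, and
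$$M_\gamma(m)\cong\bigoplus_{m'\in D(m)}L(m')\otimes R_{m'}.$$
The non-zero $R_{m'}$ are irreducible and pairwise non-isomorphic representations of $G$.

\textup{(b)} The group $G$ is reductive. The image of $U$ and the linear span of $G$ in $\End\,M_\gamma(m)$ are each other's commutants.

\textup{(c)} $M_\gamma(m)^G\cong L(m)$.
\end{stmt}

\pf Since $T$ is a functor, every element of $\Ext^*(\cL,\cL)$ acts by an endomorphism of the total cohomology sheaf of $T(\cL)$. So $U$ commutes with $\pi_1(E^\circ,\gamma)$, and hence with $G$.

By Lemma 4.1 and the choice of $E^\circ$, each $R_{m'}$ is concentrated in degree $0$. The decomposition in (a) therefore follows from Lemma 3.4. It is compatible with monodromy, because it is induced by a decomposition of $\cL$.

If $R_{m'}\ne0$, the simple perverse sheaf $T(\IC_{m'})$ is the intermediate extension of the local system with fibre $R_{m'}$. Hence $R_{m'}$ is irreducible. By Lemma 4.1, it is not isomorphic to $R_{m''}$ for any $m''\neq m'$. This proves (a).

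Thus $G$ has a faithful semisimple representation, and so is reductive. The $L(m')$ are simple and pairwise non-isomorphic. By the density theorem, the images of $U$ and of the group algebra of $G$ are
$$\bigoplus\End\,L(m')\otimes1\qquad\text{and}\qquad\bigoplus1\otimes\End\,R_{m'},$$
the sums being over the $m'$ with $R_{m'}\ne0$. This proves (b).

Finally, $T(\IC_m)=T(\delta_0)$ is constant of rank one, so $R_m$ is the trivial representation. By (a), no other $R_{m'}$ has a non-zero invariant vector. This proves (c). $\Box$

\subsection{}
By Lemma 3.4, the $M_\gamma(m)_V$ are the $\ell$-weight spaces of $M_\gamma(m)$. We obtain the following.

\begin{stmt}{Corollary}
\textup{(a)} The $q$-character of $L(m)$ is
$$\chi_q(L(m))=\sum_V\dim H_c^*\bigl(\M(V,W)\setminus f_\gamma^{-1}(1),\K(1-f_\gamma)\bigr)^{\pi_1(E^\circ,\gamma)}\;mA^{-V}.$$

\textup{(b)} The functor $R\mapsto\Hom_G(R,M_\gamma(m))$ takes the irreducible representations of $G$ which occur in $M_\gamma(m)$ to pairwise non-isomorphic simple $U$-modules. $\Box$
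\end{stmt}

\section{Quiver Grassmannians}

We now describe $M_\gamma(m)$ by the critical points of $f_\gamma$. We assume $E\neq0$; otherwise $D(m)=\{m\}$ and the results below are immediate. The vanishing cycle functor $\phi$ is normalized so as to preserve perversity.

\subsection{}
The identification of $\kappa^{-1}(0)$ with a variety of submodules of $K$, used in the next proof, is well known [15], [21]. For Kirillov--Reshetikhin modules, compare the proposition with [22].

\begin{stmt}{Proposition}
For every $\gamma\in E$, the set of critical points of $f_\gamma$ on $\M(V,W)$ which lie in $\kappa^{-1}(0)$ is $\Gr_V(\gamma)$.
\end{stmt}

\pf By Lemma 3.2, a point of $\kappa^{-1}(0)$ has $\alpha=0$. The equation $\mu=0$ then says that $B$ makes $V$ a $\Pi$-module. Let $\iota:V\to K$ be the $\Pi$-linear map with $\ev\circ\iota=\beta$. Stability means that $\iota$ is injective, and the point is determined by the submodule $\iota(V)$.

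Since $\mu$ is a submersion, the point is critical if and only if there is an $I$-graded endomorphism $\xi$ of $V$, of degree $q^2$, for which
$$d\bigl(f_\gamma-\tr(\xi\mu)\bigr)=0.$$
At $\alpha=0$, the derivatives in the directions of $\beta$ vanish identically. The derivatives in the directions of $B$ vanish if and only if $\xi$ commutes with all the $B_h$. Those in the directions of $\alpha$ vanish if and only if
$$\beta\xi=\sum_{p\in\cP}\gamma_p\,\beta B_p.$$
By (\ref{gt}), these conditions say that $\xi$ is $\Pi$-linear and $\iota\xi=\tilde\gamma\iota$. Such a $\xi$ exists exactly when $\tilde\gamma$ preserves $\iota(V)$. $\Box$

\subsection{}
Let $\mathbb P$ be the projective completion of $E^*$, with hyperplane at infinity $\mathbb H=\{x_0=0\}$. Choose an algebraic Whitney stratification of $\mathbb P$, with connected strata, in which $\{0\}$ and $\mathbb H$ are unions of strata and the $\IC_{m'}$ are constructible. A \emph{critical point} of the linear function $\gamma$ will mean a critical point of its restriction to a stratum in $E^*$. For $c\in\C$, put
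$$\Psi_c(F)=H^*\bigl(\gamma^{-1}(c),\phi_{\gamma-c}F\bigr).$$

\begin{stmt}{Lemma}
For $\gamma$ in a dense Zariski open subset of $E^\circ$, the following hold.

\textup{(a)} The function $\gamma$ has finitely many critical points. None of them has value $1$, and the origin is the only one with value $0$.

\textup{(b)} If $F$ is one of the $\IC_{m'}$, then $\Psi_c(F)$ is concentrated in degree $0$. It is the cohomology of the vanishing cycles of $R\gamma_!F$ at $c$.
\end{stmt}

\pf (a) Let $S\subset E^*$ be a stratum, and let $\Lambda_S\subset E^*\times E$ be its conormal bundle. This is irreducible of dimension $N$, so the projection $\Lambda_S\to E$ has finite generic fibres.

The function $c(x,\gamma)=\langle\gamma,x\rangle$ on $\Lambda_S$ is not identically $1$, since $\Lambda_S$ is conic in $\gamma$. Hence the locus $c=1$ does not dominate $E$.

Suppose now that $S\ne\{0\}$. If $c$ is not identically $0$, the locus $c=0$ does not dominate $E$ either. If $c$ is identically $0$, then on $\Lambda_S$ we have
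$$0=dc=\langle\gamma,dx\rangle+\langle d\gamma,x\rangle=\langle d\gamma,x\rangle.$$
As $x\ne0$, the projection $\Lambda_S\to E$ is nowhere a submersion, and so is not dominant. This proves (a).

(b) The sheaf $\phi_{\gamma-c}F$ is perverse, and by (a) it has finite support. This gives the first assertion.

By Bertini's theorem, we may assume that the hyperplane $\mathbb A=\{\gamma=0\}$ of $\mathbb H$ is transverse to the strata in $\mathbb H$. Consider
$$X=\{(x,t)\in\mathbb P\times\C:\ \gamma(x)=tx_0\}.$$
It is the disjoint union of $\mathbb A\times\C$ and the graph of $\gamma$, which we identify with $E^*$. The hypersurface $X$ is transverse to every $S\times\C$. It therefore inherits a Whitney stratification, for which the extension $\bar F$ of $F$ by zero is constructible.

The strata in $\mathbb A\times\C$ are products $(S\cap\mathbb A)\times\C$, on which $t$ is a submersion. So $\phi_{t-c}\bar F$ vanishes along $\mathbb A\times\C$. The map $t:X\to\C$ is proper, and $Rt_*\bar F=R\gamma_!F$. Since vanishing cycles commute with proper direct images, the second assertion follows. $\Box$

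\subsection{}
Let $\gamma$ be as in Lemma 5.2. Let $\phi_V$ be the restriction of $\phi_{f_\gamma}\C_{\M(V,W)}$ to $\Gr_V(\gamma)$, and set
$$Q_\gamma(m)=\bigoplus_VH^*(\Gr_V(\gamma),\phi_V).$$

\begin{stmt}{Theorem}
For every $c\in\C$, the space
$$M_c=H^*\bigl(f_\gamma^{-1}(c),\phi_{f_\gamma-c}\C_{\M(W)}\bigr)$$
is a semisimple $U$-module, and
$$M_\gamma(m)\cong\bigoplus_{c\in\C}M_c,\qquad M_0\cong Q_\gamma(m).$$
The module $L(m)$ occurs once in $Q_\gamma(m)$, and does not occur in $M_c$ for $c\ne0$.
\end{stmt}

\pf Since $\kappa$ is proper, $M_c=\Psi_c(\cL)$. By Lemmas 3.4 and 5.2 (b),
$$M_c\cong\bigoplus_{m'}L(m')\otimes\Psi_c(\IC_{m'}).$$
The space $\Psi_c(\delta_0)$ is one-dimensional if $c=0$, and zero otherwise. This gives the multiplicities of $L(m)$.

To prove the decomposition of $M_\gamma(m)$, it suffices to show that, for $F=\IC_{m'}$,
\begin{equation}\label{dim}
\dim\Phi_\gamma(F)=\sum_c\dim\Psi_c(F).
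\end{equation}
All these spaces lie in degree $0$, so we may compare Euler characteristics. Put $P=R\gamma_!F$. By Lemma 5.2, $P$ is locally constant away from the critical values, and $1$ is not a critical value. Hence
$$\chi(\Psi_c(F))=\chi(P_c)-\chi(P_1).$$
Tensoring with a rank one local system does not change Euler characteristics, so
$$\chi(\Phi_\gamma(F))=\chi_c(\C\setminus\{1\},P)=\sum_c\bigl(\chi(P_c)-\chi(P_1)\bigr).$$
This proves (\ref{dim}).

By Lemma 5.2 (a), $\phi_\gamma\cL$ is supported at the origin. By proper base change, $M_0$ is therefore the cohomology of $\kappa^{-1}(0)$ with coefficients in $\phi_{f_\gamma}\C$. This sheaf is supported on the critical locus of $f_\gamma$, so Proposition 5.1 gives $M_0\cong Q_\gamma(m)$. $\Box$

\subsection{}
We now give a condition under which the quiver Grassmannians suffice.

\begin{stmt}{Definition}
The monomial $m$ is balanced if there is a function $d:I\times\C^\times\to\mathbb Z$ such that $d(j,b)-d(i,a)=1$ whenever $E^*$ has a non-zero summand $\Hom(W_i(a),W_j(b))$.
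\end{stmt}

Every monomial $Y_{i,a}^rY_{j,b}^s$ is balanced, because the summands of $E^*$ go in only one direction. The monomials considered in [18] are also balanced.

\begin{stmt}{Theorem}
Suppose that $m$ is balanced. On a dense Zariski open subset of $E$, the spaces $H^*(\Gr_V(\gamma),\phi_V)$ are the fibres of local systems. Theorem 4.2 holds with $Q_\gamma(m)$ and its monodromy group in place of $M_\gamma(m)$ and $G$, and with $R_{m'}=\Psi_0(\IC_{m'})$. In particular,
$$\chi_q(L(m))=\sum_V\dim H^*(\Gr_V(\gamma),\phi_V)^{\pi_1}\;mA^{-V}.$$
\end{stmt}

\pf Let $z\in\C^\times$ act on $W_i(a)$ by $z^{d(i,a)}$. This defines an action on $\M(W)$, and $\kappa$ intertwines it with scalar multiplication on $E^*$. So $\cL$ and its summands are locally constant along the orbits of $\C^\times$.

We may therefore apply the Fourier--Sato transform on $E^*$ itself. The $\IC_{m'}^\wedge[N]$ are pairwise non-isomorphic simple perverse sheaves, and $\delta_0^\wedge$ is constant of rank one.

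Let $F$ be a summand of $\cL$. The stalk of $F^\wedge$ at $\gamma$ is
$$R\Gamma_c\bigl(\{\mathrm{Re}\,t\le0\},R\gamma_!F\bigr).$$
The sheaf $R\gamma_!F$ is locally constant on $\C^\times$, so this complex is its complex of vanishing cycles at $0$. For generic $\gamma$, its cohomology is $\Psi_0(F)$, by Lemma 5.2 (b). In particular the stalk cohomology of $\cL_V^\wedge$ is $H^*(\Gr_V(\gamma),\phi_V)$. The proof of Theorem 4.2 now applies, with $F\mapsto F^\wedge[N]$ in place of $T$. $\Box$

\section{Comparison with results of Chari--Pressley and Kashiwara--Saito}

We first transfer the duality to affine Hecke algebras. We then show that $L(m)$, $Q_\gamma(m)$ and $M_\gamma(m)$ differ in general.

\subsection{}
Let $\g=sl_{n+1}$, and suppose that $\ell=\sum_{i,a}i\dim W_i(a)$ is at most $n$. Let $\mathcal F$ be the functor of [2, Theorem 4.2]. By [2, Theorem 7.6], $L(m)=\mathcal F(Z)$, where $Z$ is the simple $\hat H_\ell(q^2)$-module whose multisegment has one segment of length $i$ for each factor $Y_{i,a}$ of $m$.

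\begin{stmt}{Corollary}
There is a semisimple $\hat H_\ell(q^2)$-module $Z_\gamma$, with a commuting action of $G$, such that $\mathcal F(Z_\gamma)\cong M_\gamma(m)$. The two actions on $Z_\gamma$ generate each other's commutants, and $Z_\gamma^G\cong Z$.
\end{stmt}

\pf The $L(m')$ with $m'\in D(m)$ are subquotients of a tensor product of fundamental modules of total level $\ell$. Hence $M_\gamma(m)$ has level $\ell$. On such modules $\mathcal F$ is an equivalence, so it transports the $G$-action and the decomposition in Theorem 4.2 (a). The remaining assertions follow from that decomposition, as in the proof of the theorem. $\Box$

\subsection{}
The non-zero critical values do contribute. Take $\g=sl_4$ and $m=Y_{2,1}Y_{2,q^2}Y_{2,q^4}$, and let $\cP$ contain the loop $2\to1\to2$. Then $\dim E=3$.

Let $V$ be the sum of three lines $V_2(q^3)$, $V_1(q^2)$ and $V_2(q)$. Stability and the equation $\mu=0$ force both components of $\beta$, and the map $V_1(q^2)\to V_2(q)$, to be non-zero. Normalize these three maps to be $1$. The other component of $B$ is then determined by $\mu=0$. Thus $\M(V,W)\cong\C^2$, the coordinates $x$, $y$ being the two components of $\alpha$, and
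$$f_\gamma=\gamma_1x+\gamma_2y\pm\gamma_3xy.$$

For generic $\gamma$, this function has a single critical point. It is non-degenerate, and its value $\mp\gamma_1\gamma_2/\gamma_3$ is not zero. By Theorem 5.3, the $\ell$-weight $mA^{-V}=Y_{3,q}Y_{3,q^3}$ occurs in $M_\gamma(m)$ but not in $Q_\gamma(m)$.

\subsection{}
Nor is $Q_\gamma(m)$ always simple. For generic $\gamma$, the dimension of $\Psi_0(\IC_{m'})$ is the multiplicity of the cotangent fibre at $0$ in the characteristic cycle of $\IC_{m'}$. This number does not depend on the embedding of $\M_0(W)$.

Kashiwara and Saito [12, Theorem 7.2.1] found two distinct orbits $O$, $O'$ of representations of a quiver of type $A_5$ such that the conormal bundle of $O$ lies in the singular support of the intersection complex of $O'$. By [7, Theorem 9.11], this representation space is a variety $\M_0(W')$ for $\g=sl_6$, and its orbits are Nakajima's strata. By [16, Theorem 3.3.2], a transversal slice to $O$ is locally isomorphic to $\M_0(W)$, where $W$ corresponds to the monomial $m$ that labels $O$.

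For this $m$, we therefore have $\Psi_0(\IC_{m'})\ne0$ for some $m'\ne m$. So $Q_\gamma(m)$ is strictly larger than $L(m)$, and one cannot dispense with taking invariants.

\section*{References}

\noindent 1. Brylinski, J.-L., Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques, Ast\'erisque 140--141 (1986), 3--134.

\noindent 2. Chari, V. and Pressley, A., Quantum affine algebras and affine Hecke algebras, Pacific J. Math. 174 (1996), 295--326.

\noindent 3. D'Agnolo, A. and Eastwood, M., Radon and Fourier transforms for $\mathcal D$-modules, Adv. Math. 180 (2003), 452--485.

\noindent 4. Droschl, J., Socle formulas and pole orders in type A via vanishing cycles, arXiv:2612.02107.

\noindent 5. Frenkel, E. and Reshetikhin, N., The $q$-characters of representations of quantum affine algebras and deformations of $W$-algebras, Contemp. Math. 248 (1999), 163--205.

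\noindent 6. Hernandez, D. and Leclerc, B., Cluster algebras and quantum affine algebras, Duke Math. J. 154 (2010), 265--341.

\noindent 7. Hernandez, D. and Leclerc, B., Quantum Grothendieck rings and derived Hall algebras, J. Reine Angew. Math. 701 (2015), 77--126.

\noindent 8. Hernandez, D. and Leclerc, B., A cluster algebra approach to $q$-characters of Kirillov--Reshetikhin modules, J. Eur. Math. Soc. 18 (2016), 1113--1159.

\noindent 9. Hotta, R. and Kashiwara, M., The invariant holonomic system on a semisimple Lie algebra, Invent. Math. 75 (1984), 327--358.

\noindent 10. Kang, S.-J., Kashiwara, M. and Kim, M., Symmetric quiver Hecke algebras and $R$-matrices of quantum affine algebras, Invent. Math. 211 (2018), 591--685.

\noindent 11. Kashiwara, M., Kim, M., Oh, S.-j. and Park, E., Monoidal categorification and quantum affine algebras II, Invent. Math. 236 (2024), 837--924.

\noindent 12. Kashiwara, M. and Saito, Y., Geometric construction of crystal bases, Duke Math. J. 89 (1997), 9--36.

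\noindent 13. Kashiwara, M. and Schapira, P., \textit{Sheaves on Manifolds}, Springer, 1990.

\noindent 14. Leclerc, B., Imaginary vectors in the dual canonical basis of $U_q(\mathfrak n)$, Transform. Groups 8 (2003), 95--104.

\noindent 15. Lusztig, G., On quiver varieties, Adv. Math. 136 (1998), 141--182.

\noindent 16. Nakajima, H., Quiver varieties and finite dimensional representations of quantum affine algebras, J. Amer. Math. Soc. 14 (2001), 145--238.

\noindent 17. Nakajima, H., Quiver varieties and $t$-analogs of $q$-characters of quantum affine algebras, Ann. of Math. 160 (2004), 1057--1097.

\noindent 18. Nakajima, H., Quiver varieties and cluster algebras, Kyoto J. Math. 51 (2011), 71--126.

\noindent 19. Negu\c{t}, A., Quiver moduli and quantum loop algebras, arXiv:2509.20815.

\noindent 20. Qin, F., Triangular bases in quantum cluster algebras and monoidal categorification conjectures, Duke Math. J. 166 (2017), 2337--2442.

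\noindent 21. Savage, A. and Tingley, P., Quiver Grassmannians, quiver varieties and the preprojective algebra, Pacific J. Math. 251 (2011), 393--429.

\noindent 22. Varagnolo, M. and Vasserot, E., Quantum loop groups and critical convolution algebras, arXiv:2302.01418.

\end{document}
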